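# Unbounded generation time via tensor products of Kronecker algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Iyama's finiteness theorem, a module $X$ over an artin algebra is a direct summand of a module whose endomorphism ring has global dimension at most the length of $X$. In the derived category, the generation time takes the place of this global dimension, and Orlov has asked whether the generation times of all generators of the derived category of a smooth variety are bounded. We show that they are not. Over the tensor product of two wild Kronecker algebras, the generation time of a module is not bounded by any computable function of its length, and it is undecidable whether a module generates. It follows that the Orlov spectrum is infinite for the product of two curves of genus at least 3, for $\mathbb P^2\times\mathbb P^2$, and for the product of any two smooth complex projective surfaces.

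&nbsp;

Iyama's theorem [I], in the form given by Ringel [R1], is effective. It constructs a complement $Y$ for a given module $X$, and it bounds the global dimension of $\operatorname{End}(X\oplus Y)$ by the length $|X|$. If $X$ has the regular module as a direct summand, this global dimension also bounds the number of cones needed to build the whole bounded derived category from $X\oplus Y$ (see [Ro], [KK]). Once one object builds the category in finitely many steps, every generator does. One therefore wants to know whether the finiteness remains effective, or even uniform, when no complement is added.

The least number of steps, taken over all generators, is Rouquier's dimension. The set of all the numbers which occur is the Orlov spectrum, and Orlov [O] asked whether it is bounded for a smooth quasi-projective scheme. The spectrum is known to be finite for the projective line, for elliptic curves, and for the singularity categories of isolated hypersurface singularities, see [O], [BFK]. We know of no earlier example of a smooth projective variety, or of an algebra of finite global dimension, with infinite spectrum.

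The proof compares two facts. Whether $X$ builds the regular module in a prescribed number of steps can be decided by linear algebra (section 1). Whether it does so at all is as hard as the halting problem (sections 2 and 3). Section 4 carries the phenomenon over to varieties, and the theorem is stated in section 5. The sources of the ideas used, and the cases we cannot settle, are listed in the appendix.

**1. Preliminaries.** Let $k$ be a field. Let $X$ be an object of a triangulated category $\mathcal T$. We write $\langle X\rangle_1$ for the direct summands of finite direct sums of shifts of $X$. We write $\langle X\rangle_{t+1}$ for the direct summands of extensions of an object of $\langle X\rangle_1$ by an object of $\langle X\rangle_t$.

We call $X$ a *generator* if $\mathcal T=\bigcup_t\langle X\rangle_t$. Its *generation time* $\operatorname{gt}(X)$ is the least $t$ with $\mathcal T=\langle X\rangle_{t+1}$. The *Orlov spectrum* of $\mathcal T$ is the set of finite generation times. We consider only the categories $D^b(\operatorname{mod}\Lambda)$, for a finite-dimensional algebra $\Lambda$, and $D^b(Z)=D^b(\operatorname{coh}Z)$, for a smooth projective variety $Z$. In these, every generator has finite generation time ([BV], [Ro]).

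A map $f$ is an *$X$-ghost* if $\operatorname{Hom}(X[i],f)=0$ for all $i$. We use the ghost lemma [Ro]: *a composition of $t$ such maps which starts at an object of $\langle X\rangle_t$ is zero.*

Now let $\Lambda$ be a finite-dimensional $k$-algebra of finite global dimension, so that $D^b(\operatorname{mod}\Lambda)=K^b(\operatorname{proj}\Lambda)$. Modules are left modules. Let $\sigma\colon P\to Q$ be a map between finitely generated projective modules, and let $X$ be its cone. A module $N$, possibly of infinite dimension, is said to *invert* $\sigma$ if $\operatorname{Hom}(\sigma,N)$ is bijective.

Put $F_0=\Lambda$, and let $F_{j+1}$ be the cone of the evaluation map
$$\bigoplus_i \operatorname{Hom}(X[i],F_j)\otimes_k X[i]\longrightarrow F_j .$$
The maps $F_j\to F_{j+1}$ are $X$-ghosts. We denote the composition $F_0\to F_t$ by $g_t$.

**Proposition.**

1. *$X$ is a generator if and only if no non-zero module inverts $\sigma$.*
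2. *$\Lambda$ belongs to $\langle X\rangle_t$ if and only if $g_t=0$. Thus $X$ is a generator if and only if $g_t=0$ for some $t$.*
3. *Assume that $\Lambda$ and $\sigma$ are defined over the prime field of $k$. There is an algorithm which decides, for given $\sigma$ and $t$, whether $g_t=0$.*

Proof: (1) A compact object of $D(\operatorname{Mod}\Lambda)$ generates the category of compact objects if and only if its right orthogonal category in $D(\operatorname{Mod}\Lambda)$ is zero. This is the theorem of Ravenel and Neeman, see [BV, 2.1]. For a complex $N$ we have $\operatorname{Hom}(P,N[i])=\operatorname{Hom}(P,H^iN)$, and likewise for $Q$. Hence $N$ is right orthogonal to all shifts of $X$ if and only if every $H^iN$ inverts $\sigma$.

(2) One implication is the ghost lemma. For the other, the octahedral axiom shows that the cone of $g_t$ lies in $\langle X\rangle_t$. If $g_t=0$, then $\Lambda[1]$ is a direct summand of this cone.

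(3) The $F_j$ are bounded complexes of finitely generated projective modules. Forming them, and testing whether a chain map is homotopic to zero, amounts to solving finitely many linear equations. All these operations commute with extension of the base field, so they may be performed over the prime field. ∎

**2. Counter machines.** A *machine with $r$ counters* has a finite set of states. Each state $q$ carries one instruction, of one of three kinds:

- *stop*;
- *add:* increase counter $i$ by one and go to $q'$;
- *test:* if counter $i$ is positive, decrease it by one and go to $q'$, otherwise go to $q''$.

A *configuration* consists of a state and the $r$ values of the counters, which are natural numbers. We call the machine *mortal* if it stops from every configuration. We call it *cyclic* if some configuration recurs after a positive number of steps.

By a theorem of Minsky [M], no algorithm decides whether a given machine with two counters stops when it is started in a given state $q_0$ with empty counters.

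**Proposition.** *There is an algorithm which assigns to each machine $M$ with two counters, and each state $q_0$, a machine $M^*$ with two counters such that the following holds. If $M$ stops when started at $(q_0,0,0)$, then $M^*$ is cyclic. Otherwise $M^*$ is mortal.*

Proof: We first construct a machine $M'$ with four counters $x,y,s,t$, where $x,y$ are the counters of $M$.

Each add or test instruction of $M$ is preceded by a toll: if $t=0$, stop; otherwise decrease $t$ and increase $s$. Each stop instruction of $M$ is replaced by a reset: empty $x$, empty $y$, move the contents of $s$ to $t$, and go to $q_0$.

If $M$ stops after $m$ steps, then the configuration of $M'$ with state $q_0$, with $x=y=s=0$ and with $t=m$ recurs.

Assume that $M$ does not stop, and suppose that $M'$ has an infinite run. The reset always terminates, and because of the tolls the run cannot stay outside the reset forever. So it enters the reset infinitely often. In particular it performs a complete reset, after which it is in state $q_0$ with $x=y=0$. From then on it follows the computation of $M$ and never reaches the reset again. This is a contradiction, so $M'$ is mortal.

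Next we replace the four counters by two, using Minsky's encoding. A positive integer $n$ represents the four exponents of $2,3,5,7$ in $n$. For each state $q$ of $M'$, the machine $M^*$ has an entry state $q$. Stop states remain stop states. Any other entry state is followed by a subroutine, which first stops the machine in case the first counter is zero.

Let $p$ be the prime belonging to the counter named in the instruction of $q$. The subroutine continues with two loops.

- For *add*, the first loop empties the first counter and adds $p$ to the second for each unit. The second loop moves the second counter to the first. Then we go to $q'$.
- For *test*, the first loop empties the first counter and adds $1$ to the second after every $p$-th unit; the remainder $\rho$ is recorded in the state. If $\rho=0$, the second loop moves the second counter to the first, and we go to $q'$. If $\rho\neq0$, the second loop empties the second counter and adds $p$ to the first for each unit; then we add $\rho$ and go to $q''$.

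Started at $(q,n,0)$ with $n>0$, the machine $M^*$ simulates the run of $M'$ from the configuration represented by $n$. The factor of $n$ prime to $210$ does not change. Thus $M^*$ is cyclic if $M'$ is.

Every loop terminates, wherever it is entered. An infinite run of $M^*$ therefore traverses some subroutine from its beginning, and arrives at a configuration $(q,n,0)$ with $q$ an entry state. Here $n>0$, since the run does not stop. So it yields an infinite run of $M'$. Thus $M^*$ is mortal if $M'$ is. ∎

**3. The module of a machine.** Let $K_n$ be the $n$-Kronecker algebra. It has vertices $0,1$, with idempotents $e_0,e_1$, and $n$ arrows from $0$ to $1$. We always assume $n\ge3$, and we call three of the arrows $a,b,c$. Let
$$\Lambda=K_m\otimes_kK_n\qquad(m,n\ge3).$$
This algebra has four simple modules and global dimension $2$.

A $\Lambda$-module $N$ consists of vector spaces $N_{ij}$, for $i,j\in\{0,1\}$, together with two families of maps. The arrows of the first factor give maps $N_{0j}\to N_{1j}$, among them $a_1,b_1,c_1$. The arrows of the second factor give maps $N_{i0}\to N_{i1}$, among them $a_2,b_2,c_2$. The maps of the first family commute with those of the second. We denote by $P_{ij}$ the projective module with $\operatorname{Hom}(P_{ij},N)=N_{ij}$.

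Consider the following condition on $N$:

$(*)$ *For $i,j\in\{0,1\}$, the maps*
$$a_1\colon N_{0j}\to N_{1j},\qquad (b_1,c_1)\colon N_{0j}^2\to N_{1j},$$
$$a_2\colon N_{i0}\to N_{i1},\qquad (b_2,c_2)\colon N_{i0}^2\to N_{i1}$$
*are bijective.*

It says that $N$ inverts a certain map $\sigma_0$, the direct sum of eight maps between projective modules. Each of the eight is the tensor product of a projective module with a monomorphism of projective Kronecker modules. Hence $\sigma_0$ is injective.

If $(*)$ holds, we use $a_1$ and $a_2$ to identify all four spaces with $W=N_{00}$. Then $b_i$ and $c_i$ become endomorphisms $u_i$ and $z_i$ of $W$, and we have:

$(**)$ *The maps $u_i,z_i$ are injective and $W=u_iW\oplus z_iW$, for $i=1,2$. The maps $u_1,z_1$ commute with $u_2,z_2$.*

Conversely, any $W$ with $(**)$ arises in this way, with the remaining arrows acting as zero. Under the identification, the five paths
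$$a_1a_2,\quad b_1a_2,\quad c_1a_2,\quad a_1b_2,\quad a_1c_2$$
from $N_{00}$ to $N_{11}$ become $1,u_1,z_1,u_2,z_2$.

Let $M$ be a machine with two counters and with set of states $S$. For $w\in W$ and $q\in S$, we write $w_q$ for the element of $W^S$ with entry $w$ at $q$ and zero elsewhere. Define an endomorphism $T$ of $W^S$ according to the instruction of $q$, where $i$ is the counter named in it:
$$\begin{array}{ll}
\text{stop:}& T(w_q)=0,\\
\text{add:}& T(w_q)=(u_iw)_{q'},\\
\text{test:}& T\big((u_iw+z_iw')_q\big)=w_{q'}+(z_iw')_{q''}.
\end{array}$$

We want to express the bijectivity of $1-T$ by paths. Take one copy of $W$ for each stop or add state, and two copies for each test state, say $r$ copies altogether. Define $\theta\colon W^r\to W^S$ on these copies by
$$\begin{array}{ll}
\text{stop:}& w\mapsto w_q,\\
\text{add:}& w\mapsto w_q-(u_iw)_{q'},\\
\text{test:}& w\mapsto (u_iw)_q-w_{q'}\quad\text{and}\quad w'\mapsto (z_iw')_q-(z_iw')_{q''}.
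\end{array}$$
By $(**)$, the map $\theta$ is the composition of a bijection $W^r\to W^S$ with $1-T$. Its matrix entries are integral linear combinations of $1,u_1,z_1,u_2,z_2$. Replacing these by the five paths, we obtain a map
$$\sigma_M\colon P_{11}^S\longrightarrow P_{00}^r .$$
*A module satisfying $(*)$ inverts $\sigma_M$ if and only if $1-T$ is bijective.*

The map $\sigma_M$ is injective. Indeed, $P_{11}$ is simple, so we only have to see that the rows of the matrix of $\theta$ are linearly independent over $k$. Consider a dependence relation with coefficients $\lambda_q$. The first (or only) column belonging to $q$ gives
$$\lambda_q=0,\qquad\text{or}\qquad \lambda_q-\lambda_{q'}u_i=0,\qquad\text{or}\qquad \lambda_qu_i-\lambda_{q'}=0,$$
according to the instruction of $q$. Distinct paths are linearly independent, so $\lambda_q=0$ in each case.

We put
$$X(M)=\operatorname{Cok}\sigma_0\oplus\operatorname{Cok}\sigma_M .$$
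This is a module of projective dimension $1$, and it is isomorphic to the cone of $\sigma_0\oplus\sigma_M$. It is defined over the prime field and can be computed from $M$.

**Proposition.** *If $M$ is cyclic, then $X(M)$ generates $D^b(\operatorname{mod}\Lambda)$. If $M$ is mortal, it does not.*

Proof: Let $W$ satisfy $(**)$, and put $W_{ij}=u_1^iu_2^jz_1z_2W$ for $i,j\ge0$.

Iterating the decomposition $W=z_1W\oplus u_1W$, we see that the subspaces $u_1^iz_1W$ are independent. The same holds for the subspaces $u_2^jz_2W$. Since $W_{ij}=u_1^iz_1(u_2^jz_2W)$ and $u_1^iz_1$ is injective, all the $W_{ij}$ are independent.

For a configuration $\gamma=(q,i,j)$ and $w\in W$, put
$$[\gamma,w]=(u_1^iu_2^jz_1z_2w)_q .$$
The definition of $T$ and the commutation rules show that $T[\gamma,w]=[\gamma',w]$, where $\gamma'$ is the successor of $\gamma$. If $q$ is a stop state, then $T[\gamma,w]=0$.

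Assume that $M$ is cyclic, and let $\gamma_1,\dots,\gamma_l$ be the distinct configurations of a cycle. If $W$ contains an element $w\ne0$, then $\sum_h[\gamma_h,w]$ is non-zero and is fixed by $T$. So $1-T$ is not injective. Thus no non-zero module inverts $\sigma_0\oplus\sigma_M$, and $X(M)$ is a generator by Proposition 1.

Assume that $M$ is mortal. Let $U$ be the vector space with basis $v_1,v_2,\dots$, and define
$$uv_h=v_{2h},\qquad zv_h=v_{2h-1}.$$
Then $U=uU\oplus zU$, and also $U=\bigoplus_{i\ge 0}u^izU$. Take $W=U\otimes U$, with $u_1,z_1$ acting on the first factor and $u_2,z_2$ on the second.

Now $(**)$ holds and $W=\bigoplus W_{ij}$. Hence the elements $[\gamma,w]$ span $W^S$. Each of them is annihilated by a power of $T$, because $M$ is mortal. So $T$ is locally nilpotent and $1-T$ is bijective. The corresponding non-zero module inverts $\sigma_0\oplus\sigma_M$, and by Proposition 1 the module $X(M)$ is not a generator. ∎

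**4. Varieties which carry an algebra.** Let $Z$ be a smooth projective variety over $k$. Let $\Gamma$ be a finite-dimensional algebra of finite global dimension. By a *$\Gamma$-complex* we mean a bounded complex of quasi-coherent sheaves on $Z$ with coherent cohomology, on which $\Gamma$ acts from the right.

We say that $Z$ *carries* $\Gamma$ if there are $\Gamma$-complexes $E,F$ and an object $E'$ of $D^b(Z)$ with the following properties:

- (a) $E\oplus E'$ generates $D^b(Z)$.
- (b) $\operatorname{Hom}(E',F[i])=0$ for all $i$.
- (c) $\operatorname{Hom}(E,F[i])=0$ for $i\ne0$, and the $\Gamma$-$\Gamma$-bimodule $\operatorname{Hom}(E,F)$ is isomorphic to $\Gamma^r$ for some $r\ge1$.

We do not require $D^b(\operatorname{mod}\Gamma)$ to be a subcategory of $D^b(Z)$. This freedom is what allows us to treat curves.

**Proposition.**

1. *Let $Z$ carry $\Gamma$. Let $X$ be a generator of $D^b(\operatorname{mod}\Gamma)$, of the form considered in section 1, with $\Gamma\notin\langle X\rangle_t$. Then $D^b(Z)$ has a generator $G$ with $\operatorname{gt}(G)\ge t$.*
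2. *If $Z_1$ carries $\Gamma_1$ and $Z_2$ carries $\Gamma_2$, where $\Gamma_1,\Gamma_2$ are Kronecker algebras, then $Z_1\times Z_2$ carries $\Gamma_1\otimes\Gamma_2$.*
3. *Let $\pi\colon Z\to\mathbb P^d$ be finite, with $d\ge2$. If there is a coherent sheaf $\mathcal U$ with $\pi_*\mathcal U\cong\mathcal O^r$ for some $r\ge1$, then $Z$ carries $K_{d+1}$.*
4. *If $k$ is algebraically closed, a smooth projective curve of genus $g\ge3$ carries $K_g$.*

Proof: (1) Consider the exact functors $\Phi=E\otimes_\Gamma-$ and $\Theta=F\otimes_\Gamma-$ from $K^b(\operatorname{proj}\Gamma)$ to $D^b(Z)$. By (c), the complex of bimodules $\operatorname{RHom}(E,F)$ is quasi-isomorphic to $\Gamma^r$. We therefore have natural isomorphisms
$$\operatorname{Hom}(\Phi Y,\Theta Y')\cong\operatorname{Hom}\big(Y,\operatorname{RHom}(E,F)\otimes_\Gamma Y'\big)\cong\operatorname{Hom}(Y,Y')^r .$$
Also, $\operatorname{Hom}(E'[i],\Theta Y')=0$ for all $i$, by (b).

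Put $G=\Phi X\oplus E'$. Since $X$ builds $\Gamma$, the object $\Phi X$ builds $\Phi\Gamma=E$. So $G$ is a generator, by (a).

The formulas above show that $\Theta$ is faithful and sends $X$-ghosts to $G$-ghosts. By Proposition 1 we have $g_t\neq0$. Thus $\Theta g_t$ is a non-zero composition of $t$ maps which are $G$-ghosts. The ghost lemma gives $\Theta\Gamma\notin\langle G\rangle_t$, and therefore $\operatorname{gt}(G)\ge t$.

(2) Let $E^{(l)},F^{(l)},E'^{(l)}$ be the data for $Z_l$. Take $E=E^{(1)}\boxtimes E^{(2)}$ and $F=F^{(1)}\boxtimes F^{(2)}$. Let $E'$ be the sum of the three other summands of
$$(E^{(1)}\oplus E'^{(1)})\boxtimes(E^{(2)}\oplus E'^{(2)}).$$
An exterior product of generators is a generator [BV, 3.4], which gives (a). Properties (b) and (c) follow from the Künneth formula.

(3) The endomorphism ring of $\mathcal O\oplus\mathcal O(1)$ on $\mathbb P^d$ is $K_{d+1}$. Take
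$$E=\pi^*(\mathcal O\oplus\mathcal O(1)),\qquad F=\mathcal U\otimes E,\qquad E'=\pi^*(\mathcal O(2)\oplus\dots\oplus\mathcal O(d)).$$
The object $E\oplus E'$ builds all powers of the ample line bundle $\pi^*\mathcal O(1)$, so it is a generator. For vector bundles $A,B$ on $\mathbb P^d$, the projection formula gives
$$\operatorname{RHom}(\pi^*A,\mathcal U\otimes\pi^*B)\cong\operatorname{RHom}(A,B)^r ,$$
naturally in $A$ and $B$. This yields (b) and (c).

(4) Let $\omega$ be the canonical bundle, and fix a point $p$. Choose a line bundle $B$ of degree $g-1$ with $H^*(B)=0$. Then $H^1(B(p))=0$, and $H^0(B(p))$ is spanned by one section $s$. We regard $s$ as a map $\mathcal O(-p)\to B$. Its divisor $D$ has degree $g$.

Next, choose a line bundle $A$ of degree $g-2$ such that

- (i) $H^*(A(p))=0$;
- (ii) $H^0\big(\omega\otimes A^{-1}\otimes B^{-1}(D'-p)\big)=0$ for all divisors $D'$ with $0\le D'\le D$ and $D'\neq D$.

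A general $A$ will do. Indeed, only finitely many line bundles occur in (i) and (ii), each has degree at most $g-1$, and each is general when $A$ is. By (i), we have $H^0(A)=0$, and $H^1(A)$ is spanned by one element $h$.

The spaces $V=\operatorname{Ext}^1(\mathcal O,\mathcal O(-p))$ and $V'=\operatorname{Ext}^1(B,A)$ both have dimension $g$. Form the universal extension
$$0\longrightarrow A\otimes V'^*\longrightarrow N\longrightarrow B\longrightarrow0 .$$
Write $\iota_\lambda\colon A\to N$ for the map given by $\lambda\in V'^*$. Since $H^*(B)=0$, we have $H^0(N)=0$, and $\lambda\mapsto\iota_\lambda h$ is a bijection $V'^*\to H^1(N)$. By (i), the map $s$ has a unique lifting $\tilde s\colon\mathcal O(-p)\to N$. This lifting spans $\operatorname{Hom}(\mathcal O(-p),N)$, and $\operatorname{Ext}^1(\mathcal O(-p),N)=0$.

We claim that *the map $V\to H^1(N)$, $\xi\mapsto\tilde s\xi$, is bijective.* Both spaces have dimension $g$, so it is enough to prove injectivity. Let $\xi\ne0$ be the class of
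$$0\longrightarrow\mathcal O(-p)\longrightarrow R\longrightarrow\mathcal O\longrightarrow0 ,$$
and suppose that $\tilde s\xi=0$. Then $\tilde s$ extends to a map $R\to N$. Let $f\colon R\to B$ be its composition with $N\to B$. Since $f$ lifts to the universal extension, the induced map
$$f^*\colon\operatorname{Ext}^1(B,A)\longrightarrow\operatorname{Ext}^1(R,A)$$
is zero.

As $f$ extends $s$, its image is $B(-D')$ with $0\le D'\le D$. If $D'=D$, the image is the image of $s$, so that $f$ splits $\xi$. Hence $D'\ne D$. The kernel of $f$ is the line bundle $B^{-1}(D'-p)$. By Serre duality and (ii), we get $\operatorname{Ext}^1(\operatorname{Ker}f,A)=0$. Therefore $\operatorname{Ext}^1(B(-D'),A)\to\operatorname{Ext}^1(R,A)$ is surjective.

The map $\operatorname{Ext}^1(B,A)\to\operatorname{Ext}^1(B(-D'),A)$ is surjective as well, since we are on a curve. So $f^*$ is surjective. But (i) shows that $\operatorname{Ext}^1(R,A)\cong H^1(A)\ne0$. This contradiction proves the claim.

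Choose a basis $\xi_1,\dots,\xi_g$ of $V$, and define $\lambda_l\in V'^*$ by $\iota_{\lambda_l}h=\tilde s\xi_l$. Put
$$E_1=\mathcal O,\qquad E_0=\mathcal O(-p)[1],\qquad F_1=A[1],\qquad F_0=N[1].$$
We replace $E_0$ by a bounded injective resolution, so that the $\xi_l$ are represented by chain maps $E_1\to E_0$. The algebra $K_g$ has no relations. Hence the $\xi_l$ make $E=E_0\oplus E_1$ a $K_g$-complex, and the $\iota_{\lambda_l}$ do the same for $F=F_0\oplus F_1$.

We have seen that $\operatorname{RHom}(E,F)$ is concentrated in degree $0$, with
$$\operatorname{Hom}(E_0,F_0)=k\tilde s,\qquad \operatorname{Hom}(E_1,F_1)=kh,$$
$$\operatorname{Hom}(E_0,F_1)=0,\qquad\operatorname{Hom}(E_1,F_0)=H^1(N).$$
Send $e_0$ to $\tilde s$, send $e_1$ to $h$, and send the $l$-th arrow to $\tilde s\xi_l=\iota_{\lambda_l}h$. By the claim, this is an isomorphism of bimodules $K_g\to\operatorname{Hom}(E,F)$.

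Finally, $E$ builds the skyscraper sheaf at $p$, and hence all the line bundles $\mathcal O(jp)$. So $E$ is a generator, and we may take $E'=0$. ∎

**5. Theorem.**

(a) *Let $k$ be any field, and let $\Lambda=K_m\otimes_kK_n$ with $m,n\ge3$. No algorithm decides whether a given $\Lambda$-module of projective dimension $1$, defined over the prime field, generates $D^b(\operatorname{mod}\Lambda)$. For every computable function $f\colon\mathbb N\to\mathbb N$, there is such a module $X$ which is a generator and satisfies*
$$f(|X|)\le\operatorname{gt}(X)<\infty .$$
*In particular, the Orlov spectrum of $D^b(\operatorname{mod}\Lambda)$ is infinite.*

(b) *Let $Z_1$ and $Z_2$ be smooth projective varieties, each of which carries a Kronecker algebra with at least three arrows. Then the Orlov spectrum of $D^b(Z_1\times Z_2)$ is infinite.*

Proof: Let $M$ be a machine with two counters and $q_0$ a state. By Propositions 2 and 3, the module $X(M^*)$ is a generator if and only if $M$ stops when started at $(q_0,0,0)$. By Minsky's theorem, this cannot be decided by an algorithm.

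Let $f$ be computable; we may assume $f\ge1$. Suppose that every generator of the form $X=X(M^*)$ satisfies $\Lambda\in\langle X\rangle_{f(|X|)}$. Given $M$ and $q_0$, we could then compute $X=X(M^*)$ and $t=f(|X|)$, and test whether $g_t=0$, using Proposition 1. This would decide whether $M$ stops.

Hence there is a generator $X=X(M^*)$ with $\Lambda\notin\langle X\rangle_{f(|X|)}$. It satisfies $\operatorname{gt}(X)\ge f(|X|)$, and this proves (a).

Taking $f$ constant, we obtain for every $t$ a generator $X$ with $\Lambda\notin\langle X\rangle_t$. Assertion (b) now follows from parts (1) and (2) of Proposition 4. ∎

We list some consequences.

**(1)** Orlov's question has a negative answer, already for surfaces. *If $C_1$ and $C_2$ are smooth projective curves of genus at least $3$ over an algebraically closed field, then the Orlov spectrum of $C_1\times C_2$ is infinite.*

Examples of every higher dimension follow. Let $Z'$ be a smooth projective variety with a rational point $z$, and let $G'$ be a generator of $D^b(Z')$. Restriction to $Z\times\{z\}$ is a dense functor which maps $G\boxtimes G'$ into $\langle G\rangle_1$. So $\operatorname{gt}(G\boxtimes G')\ge\operatorname{gt}(G)$.

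**(2)** A full strong exceptional collection of line bundles does not prevent the phenomenon. *For $d,d'\ge2$ and any field, the Orlov spectrum of $\mathbb P^d\times\mathbb P^{d'}$ is infinite.* Here we apply Proposition 4(3) with $\pi$ the identity.

**(3)** If $\pi$ is a finite linear projection, the sheaves $\mathcal U$ in Proposition 4(3) are precisely the Ulrich sheaves [ES]. They exist on every complete intersection [HUB]. They also exist on every smooth complex projective surface, for a suitable embedding [CH]. Thus *the Orlov spectrum of $Z_1\times Z_2$ is infinite whenever each factor is a curve of genus at least $3$, a surface, or a complete intersection of dimension at least $2$* (all of them smooth, projective and defined over $\mathbb C$).

**(4)** Let us return to Iyama's theorem. The quiver of $\Lambda=K_3\otimes K_3$ has no oriented cycles, so $\Lambda$ is left strongly quasi-hereditary. Its global dimension is $2$, and its representation dimension is $4$ by [R2]. For each module $X$, Iyama's complement leads to a global dimension of at most $|X|$. Nevertheless, *no computable function of $|X|$ bounds the number of cones which a generator $X$ needs by itself.*

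&nbsp;

## Appendix

**A1. What remains open.** Our construction needs two commuting wild directions, one for each counter. We do not know whether the Orlov spectrum is finite for a wild hereditary algebra, for a curve of genus at least $2$, or for $\mathbb P^2$. The argument of Proposition 4(1) shows that if it is infinite for $K_g$, with $g\ge3$, then it is infinite for every curve of genus $g$.

The theorem concerns the upper end of the spectrum. It says nothing about Orlov's conjecture that the minimum equals the dimension of the variety, and it gives no new values of the representation dimension.

**A2. Historical remarks.** Strong generators were introduced by Bondal and Van den Bergh [BV]. Their relation to the representation dimension is due to Rouquier [Ro].

The work closest to ours is that of Ballard, Favero and Katzarkov [BFK]. They obtain lower bounds for generation times from sequences of ghost maps, and they show that the spectrum of a curve of genus $g$ reaches at least $4g$. There the generation time grows with the variety, whereas here the variety is fixed.

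Neeman, Ranicki and Schofield [NRS] showed that inverting maps between projective modules over a finite-dimensional algebra can produce an arbitrary finitely presented algebra, up to Morita equivalence. The spaces $W$ of section 3 are the modules over the tensor square of Leavitt's algebra [L].

The idea of letting two commuting structures of this kind simulate a machine occurs in the work of Belk and Bleak [BB] on the Brin–Thompson group $2V$. Grabowski [G] has used operators built from Turing machines to prove that the vanishing of a kernel can be undecidable. The clock and the prime encoding of section 2 are standard devices in the theory of counter machines.

Proposition 4(4) is a derived form of the wildness of curves of higher genus, for which we refer to Drozd and Greuel [DG]. The pairing in its proof is a triple Massey product of the kind studied by Polishchuk [P].

&nbsp;
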